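# Load Balancing in Graph Streams Requires Polylogarithmically Many Passes

Claude

*Autonomous unpublished manuscript*

## Abstract

In the load balancing problem, each client of an $n$-vertex bipartite graph must be assigned to an adjacent server so that no server receives too many clients. Assadi, Bernstein, and Langley gave a semi-streaming $O(1)$-approximation that makes $O(\log n)$ passes and works for all $\ell_p$-norms at once. For approximation ratios of 2 or more, the known lower bounds apply only to a single pass.

Our main result is that every semi-streaming algorithm with a constant or polylogarithmic approximation ratio needs $(\log n)^{1/4-o(1)}$ passes. This holds for randomized algorithms that only estimate the optimal maximum load of unweighted clients. The pass complexity of $O(1)$-approximate load balancing is therefore $(\log n)^{\Theta(1)}$.

The proof also shows that, within the same number of passes, estimating the maximum matching size of an insertion-only stream to any polylogarithmic factor requires $n^{1-o(1)}$ space.

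## 1 Introduction

An instance of *load balancing* is a bipartite graph between *clients* and *servers*. An *assignment* sends every client to a neighboring server, and the *load* of a server is the number, or total weight, of the clients it receives. The min-max objective is the largest load. The *all-norm* problem [AERW04] asks for one assignment whose load vector is nearly optimal in every $\ell_p$-norm, including $\ell_\infty$.

We study these problems in the semi-streaming model [FKM+05]. The algorithm reads the edges in an adversarial order, possibly several times, and has $n\operatorname{polylog} n$ bits of memory.

Konrad and Rosén [KR16] gave an $O(\sqrt n)$-approximation in one pass and an $O(\log n)$-approximation in $O(\log n)$ passes. Assadi, Bernstein, and Langley [ABL23] improved the second ratio to a constant, for weighted clients and all norms. For one pass, Assadi, Bernstein, Langley, Lau, and Wang [ABL+25] proved that the ratio must be at least $n^{1/4-o(1)}$. Hoppenworth, Mahabadi, and Tarnawski [HMT26] recently adapted the $O(n^{1/3})$-approximate sparsifier of [KR16] to one pass.

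Much less is known about the number of passes needed for a good approximation. A ratio below 2 detects perfect matchings, so it requires $\Omega(\log n/\log\log n)$ passes [GO16]. That argument says nothing about larger ratios, and [ABL+25] raise multi-pass lower bounds as an open direction. To our knowledge, no published result excludes an $O(1)$-approximation in two passes.

### 1.1 Our results

**Theorem 1.1** (Formalized in Theorem 4.14). *For $\alpha\ge2$, every randomized semi-streaming $\alpha$-approximation algorithm for load balancing makes at least*
$$\left(\frac{\log n}{\log\alpha}\right)^{1/4}\Big/(\log\log n)^{O(1)}$$
*passes, even for unweighted clients and the min-max objective.*

Thus the $O(\log n)$ passes of [ABL23] can be improved at most polynomially. In particular, $\operatorname{poly}(\log\log n)$ passes do not suffice. We do not determine the exact exponent, which lies between $1/4$ and $1$.

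The theorem also gives the shape of the trade-off between passes and approximation. A greedy pass with server capacity $n^{1/p}\cdot\mathrm{OPT}$ leaves less than an $n^{-1/p}$ fraction of the clients unassigned, so $p$ passes give ratio $O(pn^{1/p})$. Theorem 1.1 says that the ratio is at least $n^{1/\operatorname{poly}(p,\log\log n)}$.

The proof has a second consequence.

**Theorem 1.2** (Formalized in Theorem 4.15). *With fewer passes than in Theorem 1.1, estimating the maximum matching size of a bipartite graph within a factor $\alpha$ requires $n^{1-o(1)}$ bits of memory in insertion-only streams.*

For subpolynomial $\alpha$, this nearly matches the one-pass $\tilde O(n/\alpha^2)$ upper bound of [AKL17]. The lower bounds for large $\alpha$ in that paper use edge deletions. The insertion-only bounds we know of, such as those in [AKL17, AN21], concern ratios below 2.

### 1.2 Our techniques

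Recent multi-pass lower bounds for maximal independent set [AKNS24] and approximate matching [LNNS26] use hierarchies of Ruzsa–Szemerédi graphs. A hierarchy that grows polynomially with each pass cannot prove more than $O(\log\log n)$ passes. In our construction all levels share one large set of positions, and each level multiplies the size by only $n^{o(1)}$.

The construction uses three known ideas.

- Translations inside a high-dimensional box isolate one matching from many [FLN+02, GKK12].
- Graphs can look the same locally and have very different matching sizes [KMW16, KMNT20]. Extra edges make such graphs expensive to explore non-adaptively [ABGS25].
- Vertices shared by many players absorb irrelevant edges at little cost [AKLY16].

The analysis uses density-restoring partitions [GPW17] and pointer chasing [NW93]. Our hidden parities resemble those in lower bounds for Max-Cut [KK19, FMW25].

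The main new ingredient is Lemma 4.8. It shows that such a parity stays hidden from protocols that reveal little information. Its proof changes one edge at a time and analyzes only a small tree around that edge.

## 2 Preliminaries

Logarithms are base 2. We write $\mathrm{TV}$ for total variation distance and $I$ for mutual information.

**Assignments.** Clients have unit weight, and $\mathrm{OPT}$ is the smallest possible maximum load. For any set $X$ of clients, an optimal assignment contains a matching of at least $|X|/\mathrm{OPT}$ clients of $X$. So if the edges incident to $X$ have a vertex cover of size $t$, then $\mathrm{OPT}\ge |X|/t$.

**Lifts.** A *lift* of a graph replaces every vertex by the same number of copies, and every edge by a perfect matching between the copies of its ends. Matchings and vertex covers pull back to a lift with the same relative size.

**Standard facts.** For $D,g\ge3$, there is a $D$-regular graph of girth at least $g$ on at most $D^{g}$ vertices [ES63]. By the Gilbert–Varshamov bound, $\{0,1\}^k$ contains at least $2^{k/20}$ words at pairwise distance at least $k/3$. We also use the Chernoff and Hoeffding bounds.

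**Parameters.** Let $n$ be large and $\theta=\lceil\log\log n\rceil$. From now on $p\ge1$ is the number of passes, $\alpha\ge2$, and
$$p^4\log\alpha\le(\log n)/\theta^{20}.\tag{1}$$
Set
$$\eta=\frac1{25p\alpha},\quad m=\theta^2,\quad \ell=8(p+1)m^2,\quad R=\lceil 8(\ell+1)^2\ln(1/\eta)\rceil,\quad W=p\theta^3.$$
Let $k$ be the largest integer with $W^k\Gamma^7\le n$, where $\Gamma=2^{\lfloor k/600\rfloor}$. Set
$$Z=\{0,\dots,W-1\}^k,\quad d=\lfloor\log\Gamma/\log W\rfloor,\quad h=W^d,\quad s=\lceil2k/W\rceil.$$
Elements of $Z$ are called *positions*. We have $k\ge(\log n)/\theta$ and
$$n=|Z|\Gamma^{7+o(1)},\quad \Gamma^{600}\le|Z|\le\Gamma^{O(\theta)},\quad h=\Gamma^{1-o(1)},\quad \Omega(k/\theta)\le d\le k/600.$$
Since $\ell=O(p\theta^4)$ and $R=O(p^2\theta^9\log\alpha)$, assumption (1) gives
$$\ell R\theta,\quad m^2R\theta,\quad W^2mR,\quad ps\theta\ =\ o(k).\tag{2}$$
In particular, $2^p$, $2^R$, and $(2/\eta)^\ell$ are $\Gamma^{o(1)}$.

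Let $\mathbb G$ be a vector space over $\mathbb F_2$ of size $\Gamma^2$. We identify $\mathbb F_2^R$ with its first $R$ coordinates.

## 3 High-Level Overview

This section is informal. The proof has four steps.

1. We build random graphs called *gadgets*. An *open* gadget has an almost perfect matching, and a *closed* gadget has a small vertex cover.
2. We overlay many gadgets, one for each *key*. Each key has a set of clients that can make real use of only its own gadget.
3. We arrange $p$ levels of these overlays. The open gadgets of the current key serve all remaining clients except those in the set of the next key.
4. We show that an algorithm cannot tell open from closed for most keys. It must therefore learn the keys in order, one per pass.

**Approaches that fail.** An algorithm can split its memory among all keys and sample from every gadget. If sampling distinguishes open from closed, it learns the whole chain of keys at once. So gadgets must be hard for algorithms whose memory is only slightly sublinear.

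Making open and closed gadgets locally identical is not enough. An algorithm can follow a long path in one pass if its edges arrive in order.

**Our gadgets.** We divide a gadget into many *blocks*, which arrive one after another. Most vertices of a block are shared with all other blocks. Shared vertices are few in total, so only edges between private vertices matter. While reading a block, the algorithm does not know which neighbors of a vertex are private. It finds out from other blocks, and by then the useful edges have passed.

**The analysis.** Open and closed gadgets differ by parities along long paths. We pass from one to the other by changing a single edge at a time. The effect of a change is a sum over paths leaving that edge. A path contributes appreciably only if the algorithm has paid attention to almost all of it, and we show that this is very unlikely in $p$ passes.

## 4 A Multi-Pass Lower Bound for Load Balancing

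### 4.1 Gadgets

Let $B$ be a bipartite graph with a subspace $A_x\subseteq\mathbb F_2^R$ at each vertex $x$. A *voltage* is a map $c:E(B)\to\mathbb F_2^R$. The graph $B[c]$ has vertices $(x,\sigma)$ with $\sigma\in A_x$. It joins $(x,\sigma)$ to $(y,\sigma')$ when $xy\in E(B)$ and $\sigma+\sigma'=c(xy)$.

**Lemma 4.1.** *There is a bipartite graph $B$ of size $\Gamma^{o(1)}$, maximum degree at most $2^R$, and girth greater than $2\ell+1$, with subspaces $A_x$ and a voltage $c^*$, such that:*

1. *$B[c^*]$ has a perfect matching.*
2. *$B[0]$ has a vertex cover of size at most $\eta$ times its number of clients.*
3. *If bit $r$ of $c^*(e)$ is 1, then $e$ has an end $x_0$ such that $A_x$ contains the $r$th unit vector for all $x$ within distance $\ell$ of $x_0$.*

*Proof.* Let $a=\ell+1$. Consider the path $0,1,\dots,2a$, with even vertices as clients and odd vertices as servers. The clients of a graph $B_0$ are the $R$-tuples of even vertices, and its servers are the $R$-tuples of odd vertices. Two tuples are adjacent if they are adjacent in every coordinate. Let
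$$A_x=\{\sigma:\sigma_r=0\text{ whenever }x_r\in\{0,2a\}\}.$$
Let bit $r$ of $c^*(e)$ be 1 exactly when $e$ uses the edge $\{a,a+1\}$ in coordinate $r$. Property 3 holds for the end whose $r$th coordinate is $a$.

For $R=1$, the graph $B_0[c^*]$ consists of two paths on $2a$ vertices each, so it has a perfect matching. Applying this matching in every coordinate proves property 1. There are $(2a)^R$ clients.

In $B_0[0]$, edges preserve $\sigma$. A given $\sigma$ has $\prod_r(a+(-1)^{\sigma_r})$ clients and $a^R$ servers. Take the smaller side for each $\sigma$, and bound its size by the geometric mean of the two sides. The resulting cover has size at most
$$\left(\sqrt{a(a+1)}+\sqrt{a(a-1)}\right)^R\le(2a)^R\left(1-\frac1{8a^2}\right)^R\le\eta(2a)^R.$$

To obtain large girth, take the bipartite double cover of an $|E(B_0)|$-regular graph of girth at least $2\ell+2$. Split it into perfect matchings $\pi_e$, one for each $e\in E(B_0)$. Let $B$ be the lift of $B_0$ that joins $(x,v)$ to $(y,\pi_{xy}(v))$. A cycle in $B$ gives a closed non-backtracking walk in the double cover, so $B$ has the required girth. The three properties pull back to $B$. Its size is $(2a)^{O(R\ell)}=\Gamma^{o(1)}$ by (2). ∎

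**Lemma 4.2.** *There are sets $J_e\subseteq[k]$ of size $d$, for $e\in E(B)$, of which at most $2^{O(mR)}$ are distinct, such that the sets on any path of $m$ edges cover all but at most $d$ elements of $[k]$.*

*Proof.* Greedily color $E(B)$ with $2^{O(mR)}$ colors so that every path of $m$ edges has distinct colors. Give each color an independent random $d$-subset of $[k]$. A given collection of $m$ colors misses a given $d$-set with probability at most $e^{-md^2/k}=e^{-\Omega(\theta d)}$. By (2), the number of choices is at most $2^{O(m^2R)}(ek/d)^d=e^{o(\theta d)}$. A union bound finishes the proof. ∎

A *site* is a pair $(x,z)\in V(B)\times Z$. For $e=xy$, a *link of type $e$* joins $(x,z)$ to $(y,z')$ whenever $z$ and $z'$ agree outside $J_e$. The links of type $e$ form disjoint copies of $K_{h,h}$, called *cells*.

**Definition 4.3** (Block). A *block with voltage $c$* is sampled as follows.

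1. Choose a uniformly random perfect matching in every cell.
2. Make each site *inactive* with probability $\eta$, and *active* otherwise. Give each site $v$ a uniformly random *gauge* $g(v)\in\mathbb G$.
3. Call a matching link *planted* if both ends are active. A planted link $uv$ of type $e$ has *nominal label* $g(u)+g(v)+c(e)$.
4. Make each planted link *intact* with probability $1-\eta$. Intact links receive their nominal labels. All other links receive uniformly random labels in $\mathbb G$.

All random choices are independent.

The *data* of the block consists of the label of each link and the coset $g(v)+A_x$ of each site $v=(x,z)$. The *plan* $\mathcal H$ consists of the active sites, their gauges, and the planted links with their nominal labels. Given the plan, the coordinates of the data are independent. We write $\mu_{\mathcal H}$ for this product distribution.

A *gadget* is built from $\Gamma^3$ independent blocks, possibly with different voltages. Each site $v=(x,z)$ owns a fixed set of vertices. Split this set uniformly at random into a *shared* part of size $|\mathbb G|-|A_x|$ and, for each block, a *private* part of size $|A_x|$.

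For each block, choose a uniformly random injection $w_v$ from $\mathbb G$ into these vertices, subject to mapping $g(v)+A_x$ onto the block's private part and the rest of $\mathbb G$ onto the shared part. A link $uv$ with label $\lambda$ creates the edges
$$w_u(a)\,w_v(a+\lambda)\qquad(a\in\mathbb G).$$

Finally, to avoid parallel edges, take the lift with $\Gamma^3$ copies in which an edge of block $\beta$ joins client copy $i$ to server copy $i+\beta\pmod{\Gamma^3}$.

All gadgets have the same vertex set, with equally many clients, and equally many servers, at each position. Write the client set as $Z\times\Phi$. Its size is $M=|Z|\Gamma^{6+o(1)}$, and there are at most $2M$ servers.

**Observation 4.4.** *The injections of a block are independent of its plan and data. Given these injections and the block's cosets, the edges of the other blocks can be sampled with no further knowledge of the block.*

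Indeed, by symmetry each injection is uniform for every value of the gauge. Together with the coset, it determines the shared part.

A gadget is *open* if all its blocks have voltage $c^*$, and *closed* if they all have voltage 0.

**Lemma 4.5.** *With probability at least $1-e^{-\Gamma}$, an open gadget has a matching that misses at most $5\eta M$ clients. With the same probability, a closed gadget has a vertex cover of size at most $3\eta M$.*

*Proof.* We may ignore the final lift. The number of shared vertices is at most a $2/\Gamma$ fraction of the number of clients.

Name the private vertex $w_v(g(v)+\sigma)$ of a block by $(v,\sigma)$. If all matching links were intact, they would create a lift of $B[c]$ on these vertices.

In an open gadget, this lift has a perfect matching. Each of its edges is lost with probability at most $3\eta$.

In a closed gadget, use the cover from Lemma 4.1 in every block. Add all shared vertices, and all private clients that a non-intact link joins to a private server. A private client is of the latter kind with probability at most $2^Rh\cdot2^R/|\mathbb G|=o(\eta)$.

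The blocks are independent. By Hoeffding's inequality, in either case the affected fraction of private clients exceeds its mean by more than $\eta$ with probability at most $e^{-2\eta^2\Gamma^3}\le e^{-\Gamma}$. ∎

### 4.2 From Gadgets to Load Balancing

Fix $\Gamma^{30}$ words of $\{0,1\}^k$ at pairwise distance at least $k/3$, and call them *keys*.

Let $\Omega$ be the set of triples $(D,y,y')$, where $D\subseteq[k]$, $|D|\le s$, $y\in\{0,1\}^D$, and $y'\in[W-1]^{s-|D|}$. The component $y'$ is padding. By (2), $|\Omega|^{p+1}=\Gamma^{o(1)}$. For a key $\kappa$, let
$$Y(\kappa)=\{(D,y,y'):y=\kappa|_D\}.$$
This set determines $\kappa$.

For $\omega=(D,y,y')\in Y(\kappa)$ and $z\in[W-1]^k$, replace $z_i$ by $Wy_i$ for each $i\in D$ and then subtract $\kappa$. The result is a position, denoted $\mathrm{pos}_\kappa(\omega,z)$.

Let $q=(W-1)^s$. A position $x$ has exactly $q$ preimages under $\mathrm{pos}_\kappa$ if $x+\kappa$ has at most $s$ coordinates in $\{0,W\}$, and none otherwise. By Markov's inequality, at least half of all positions have preimages.

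Given a gadget $G_\kappa$ for every key, define their *overlay* as follows.

- The clients are $\Omega\times[W-1]^k\times\Phi$.
- There are $q$ copies of each gadget server. There are also $\lceil5\eta qM\rceil$ *spare* servers, adjacent to all clients.
- For each $\kappa$ with $\omega\in Y(\kappa)$, client $(\omega,z,f)$ is adjacent to all copies of the neighbors of $(\mathrm{pos}_\kappa(\omega,z),f)$ in $G_\kappa$.

Let $X_\kappa$ be the set of clients with $\omega\in Y(\kappa)$. Then $|X_\kappa|\ge qM/2$.

**Lemma 4.6.** *Whatever the gadgets of the other keys are:*

1. *If $G_\kappa$ has a matching missing at most $5\eta M$ clients, then the overlay has a matching that covers $X_\kappa$.*
2. *If $G_\kappa$ has a vertex cover of size at most $3\eta M$, then the edges incident to $X_\kappa$ have a vertex cover of size at most $24\eta|X_\kappa|$.*

*Proof.* For part 1, match the preimages of each matched client to the copies of its partner. Match the remaining clients of $X_\kappa$ to spare servers.

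For part 2, define
$$\psi_e(x)=\sum_{i\notin J_e}(2\kappa_i-1)\left(x_i-\frac{W-1}2\right).$$
Call a position $x$ *extreme* if $|\psi_e(x)|\ge k/8$ for some $e$. By Hoeffding's inequality and (2), the fraction of extreme positions is at most $2^{O(mR)}e^{-k/(32W^2)}\le\eta$.

Consider a client of $X_\kappa$ with $\mathrm{pos}_\kappa=x$. Suppose a gadget $G_{\kappa'}$ with $\kappa'\ne\kappa$ joins it to a server at position $x'$, through a link of type $e$. Then $x'$ agrees with $x+\kappa-\kappa'$ outside $J_e$. Hence $\psi_e(x')-\psi_e(x)$ is the Hamming distance between $\kappa$ and $\kappa'$ outside $J_e$, which is at least $k/4$. So $x$ or $x'$ is extreme.

Take the clients and servers at extreme positions, the spare servers, and the pullback of the cover of $G_\kappa$. They form a cover of size at most $(1+2+6+3)\eta qM\le24\eta|X_\kappa|$. ∎

**Tables.** List all quadruples $(\omega,\beta,e,r)$ such that $\omega\in\Omega$, $\beta\in[\Gamma^3]$, and bit $r$ of $c^*(e)$ is 1. Their number is $H=\Gamma^{3+o(1)}$.

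In a *table*, every key independently receives a *tag* $(Y,t)$. The *target* $Y\subseteq\Omega$ is drawn from a prescribed distribution. Independently, the *stage* $t$ equals $H$ with probability $1/2$, and is otherwise uniform in $\{0,\dots,H-1\}$.

Given the tags, we sample an independent gadget $G_{\kappa,\omega}$ for every key $\kappa$ and every $\omega\in\Omega$. In its block $\beta$, bit $r$ of the voltage of $e$ is 1 exactly when $\omega\notin Y$ and $(\omega,\beta,e,r)$ is among the first $t$ quadruples.

At stage 0, all gadgets of the key are closed. At stage $H$, those with $\omega\in Y$ are closed and the others are open.

The table is streamed in *segments* $(\omega,\beta,e)$, in lexicographic order. For every key $\kappa$, this segment contains the edges of type $e$ in block $\beta$ of $G_{\kappa,\omega}$.

**The hard instance.** Sample a uniform key $\kappa_1$ and $p$ tables, all independently. In tables $1,\dots,p-1$, each target is $Y(\kappa')$ for a uniform key $\kappa'$. In table $p$, each target is $\emptyset$ or $\Omega$ with equal probability.

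Set $Y_1=Y(\kappa_1)$. Let $Y_{j+1}$ be the target of $\kappa_j$ in table $j$, and for $j<p$ let $\kappa_{j+1}$ be the key it determines.

The clients are the tuples
$$(\omega_1,\dots,\omega_{p+1},z,f)\in\Omega^{p+1}\times[W-1]^k\times\Phi.$$
For every $j\in[p]$ and every setting of the $\omega_i$ with $i\ne j$, consider the clients with that setting. On them we place the overlay of the gadgets $(G_{\kappa,\omega_{j+1}})_\kappa$ of table $j$, with fresh servers. In addition, every client with $\omega_1\notin Y_1$ gets a server of its own.

There are $|Z|\Gamma^{6+o(1)}\le n$ vertices, and we pad with isolated servers. Each overlay edge to a non-spare server comes from exactly one segment of one table. The stream presents these edges segment by segment, for tables $p,p-1,\dots,1$ in that order. One final segment contains all remaining edges.

The instance is *valid* if $\kappa_j$ has stage $H$ in table $j$ for every $j$. This has probability $2^{-p}$.

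**Lemma 4.7.** *Conditioned on validity, the following holds with probability $1-o(1)$. If $Y_{p+1}=\emptyset$, then $\mathrm{OPT}=1$. If $Y_{p+1}=\Omega$, then $\mathrm{OPT}>\alpha$.*

*Proof.* By a union bound, assume that the conclusion of Lemma 4.5 holds for the $p|\Omega|$ gadgets $G_{\kappa_j,\omega}$, each taken from its table $j$.

Suppose $Y_{p+1}=\emptyset$. Each client has a first index $j$ with $\omega_j\notin Y_j$. If $j=1$, it uses its own server. Otherwise $\omega_{j-1}\in Y(\kappa_{j-1})$, and $G_{\kappa_{j-1},\omega_j}$ is open in table $j-1$. The client then uses the matching from Lemma 4.6(1). Different overlays have disjoint servers, so all loads are at most 1.

Suppose $Y_{p+1}=\Omega$. Let $X$ be the set of clients with $\omega_j\in Y_j$ for all $j$. Lemma 4.6(2) applies to every overlay that meets $X$. The edges incident to $X$ therefore have a cover of size at most $24p\eta|X|<|X|/\alpha$. ∎

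### 4.3 Hiding One Bit of a Voltage

Consider the following game on the data $X$ of a single block. For each $e\in E(B)$, an *edge player* holds the labels of the links of type $e$. A *site player* holds all the cosets.

The players have independent private coins and write messages of at most $n^2$ bits on a blackboard. The site player speaks first. Then the following is repeated $p$ times: each edge player speaks once, in a fixed order, and then the site player speaks. There are $N=\Gamma^{o(1)}$ messages. They form $2p+1$ *phases*, which alternate between the site player and the edge players.

Let $\Pi$ be the transcript, and set $Q=|Z|\Gamma^{-10}$.

**Lemma 4.8.** *Suppose bit $r$ of $c^*(e_0)$ is 1. Let $c$ and $c'$ be any voltages that differ only in bit $r$ of $e_0$. For every protocol,*
$$\mathrm{TV}(\Pi\mid c,\ \Pi\mid c')\le I(X;\Pi\mid\mathcal H)/Q+\Gamma^{-10},$$
*where the information is measured under voltage $c$.*

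The proof occupies this subsection and the next.

**Rectangles.** Suppose player $i$ writes a message that has probability $\pi(X_i)$ given its input $X_i$ and the earlier messages. Let it also write a uniformly random number $u\in(0,\pi(X_i)]$, which all players ignore. Given $X_i$, the message and $u$ have joint density $\mathbf 1[u\le\pi(X_i)]$.

Given $X$, the extended transcript $\tau$ therefore has density $\prod_i\mathbf 1[X_i\in\mathcal A_i]$, for sets $\mathcal A_i$ determined by $\tau$. Define $\mathrm{cost}_i=-\log\mu_{\mathcal H}(\mathcal A_i)$. Then
$$\mathbb E\sum_i\mathrm{cost}_i=I(X;\tau\mid\mathcal H)\le I(X;\Pi\mid\mathcal H)+N\log(1+n^2).\tag{3}$$
To see the inequality, note that given $X$ and $\Pi$, the variables $\ln(1/u)$ are independent shifted exponentials, each with differential entropy 1 nat. Unconditionally, each is nonnegative with mean at most $1+n^2$, so its entropy is at most $1+\ln(1+n^2)$ nats.

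**Hybrids.** Let $x_0$ be the end of $e_0$ given by Lemma 4.1(3), and order the positions. In hybrid $j$, we start from voltage $c$. For the first $j$ positions $z$, we flip bit $r$ of the nominal label of the planted link of type $e_0$ at $(x_0,z)$, if there is one. Hybrid $|Z|$ is voltage $c'$.

We discount transcripts of large cost. Let
$$\chi_i=\min\{1,\max\{0,\,2-\mathrm{cost}_i/Q\}\},\qquad \tilde P_j(\tau)=\mathbb E_{\mathcal H}\prod_i\mu_{\mathcal H}(\mathcal A_i)\chi_i,$$
where $\mathcal H$ is drawn from hybrid $j$. The function $\tilde P_j$ is at most the density of $\tau$ in that hybrid. We will prove
$$\int|\tilde P_j-\tilde P_{j-1}|\le|Z|^{-2}.\tag{4}$$

This implies Lemma 4.8. By (4), the distance in the lemma is at most $1-\int\tilde P_0+|Z|^{-1}$. By Markov's inequality, $1-\int\tilde P_0$ is at most the right side of (3) divided by $Q$.

**The tree around the changed link.** Fix $j$, and let $z$ be the $j$th position. The ball $\mathcal T$ of radius $\ell$ around $x_0$ in $B$ is a tree, which we root at $x_0$. Its vertices at distance $\ell$ are *leaves*, and the others are *inner*. Let $b=\Gamma^{o(1)}$ be its total number of vertices and edges.

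Following the cell matchings from $(x_0,z)$ gives a map $T$ from the vertices and edges of $\mathcal T$ to sites and links. Let $U$ consist of the inactive sites and the images of the inner vertices. Let $\rho$ record:

- the set $U$;
- the matching links with no end in $U$;
- the gauges of the sites outside $U$;
- which vertices of $\mathcal T$ have active images. We call these vertices active.

Let $y$ be a non-root vertex with parent edge $e$. If $y$ is an active leaf, a site $(y,z')$ is *eligible* when it lies outside $U$ and $\rho$ records no link of type $e$ at it. For any other $y$, the site is eligible when it lies in $U$.

The *branching walk* puts the root at $(x_0,z)$. It puts each child at a uniformly random eligible site in the cell of the appropriate type that contains its parent.

**Lemma 4.9.** *Except with probability $e^{-\Gamma^{1/3}}$ over $\rho$, every cell whose type is an edge of $\mathcal T$ has at least $\eta h/2$ eligible sites on the child's side, and the law of $T$ given $\rho$ is pointwise at most twice that of the branching walk.*

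*Proof.* In such a cell, let $n_1$ and $n_2$ count the sites of $U$ on the parent's and the child's side. Let $n_3$ count the matching links with both ends in $U$. These numbers are determined by $\rho$, because the number of recorded links is $h-n_1-n_2+n_3$.

Each differs by at most 2 from a binomial variable. By the Chernoff bound, with the stated probability they are within a factor $1\pm h^{-1/4}$ of $\eta h$, $\eta h$, and $\eta^2h$ in every cell. The number of eligible sites is $n_2$ or $n_1-n_3$, which proves the first claim.

Given $\rho$, the map $T$ determines the set of inactive sites, and the size of this set does not depend on $T$. So the probability of $T$ is proportional to a product over its edges. The factor of an edge is the probability that the matching of its cell contains its link, given the set of matching links that avoid $U$.

By symmetry, this factor is $n_3/n_1$ divided by the number of eligible sites. For an edge to an active leaf, the numerator is $1-n_3/n_1$ instead. Each numerator is within $1\pm3h^{-1/4}$ of a quantity that does not depend on $T$. Since $bh^{-1/4}=o(1)$, the second claim follows. ∎

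Fix such a $\rho$. The *items* are the active inner vertices of $\mathcal T$ and the edges of $\mathcal T$ with two active ends. The map $T$ places each item at a coordinate of the data. Each edge player holds at most one item.

Call a coordinate *blank* if it is the coset of a site in $U$, or the label of a link that $\rho$ does not record. Let $\nu$ be the product distribution that is uniform on blank coordinates and agrees with $\mu_{\mathcal H}$ elsewhere. It is determined by $\rho$ and is the same in hybrids $j-1$ and $j$. The distribution $\mu_{\mathcal H}$ differs from $\nu$ only at the items, which occupy blank coordinates.

**Refining the transcript.** Let $\varepsilon=\Gamma^{-4}$. We maintain for each player a set $\mathcal A_i'\subseteq\mathcal A_i$ that contains its input. Some blank coordinates are declared *fixed*, and these are constant on $\mathcal A_i'$. A site is *touched* if its coset, or a link incident to it, is fixed.

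A set is *light* if, under $\nu$ conditioned on it, every assignment to at most $b$ unfixed blank coordinates has at most $1+\varepsilon$ times its uniform probability. Initially each $\mathcal A_i'$ is the whole input space. On its turn, a player does the following.

1. If it is the site player, it reveals and fixes the blank cosets of all touched sites.
2. It writes its extended message. The set $\mathcal A_i'$ is restricted according to steps 1 and 2.
3. It partitions $\mathcal A_i'$ into light pieces and announces the piece containing its input.

To extract a piece, start with the part of $\mathcal A_i'$ not yet covered. While the current set is not light, restrict it to a violating assignment and fix those coordinates. Repeat until $\mathcal A_i'$ is covered. This is a density-restoring partition, as in [GPW17].

Let $\tau'$ be the refined transcript. From now on $\tau'$ is generated from an input $X\sim\nu$, independently of $T$.

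**Lemma 4.10.** *Except with probability $3N2^{-Q}$ over $\tau'$, the following holds. If $\nu(\mathcal A_i)\ge2^{-3Q}$ for all $i$ at the end, then at most $|Z|\Gamma^{-5}$ sites are touched.*

*Proof.* Let $\delta_i\le1$ be the $\nu$-probability of $\mathcal A_i'$ conditioned on the values of its fixed coordinates. We follow $\delta_i$ through one turn.

Step 1 multiplies $\delta_i$ by the ratio between the conditional and the uniform probability of the revealed values. The reciprocal of this ratio has mean at most 1.

Step 2 multiplies $\delta_i$ by the fraction $\varphi'$ of $\mathcal A_i'$ that it keeps. Let $\varphi$ be the fraction of $\mathcal A_i$ that it keeps. Both are probability densities for the extended message, and $\varphi'$ is the true one. Hence $\varphi/\varphi'$ has mean at most 1.

Step 3 multiplies $\delta_i$ by at least $\zeta(1+\varepsilon)^{t/b}$, where $t$ is the number of newly fixed coordinates and $\zeta$ is the uncovered fraction when the piece was started. We have $\Pr[\zeta\le x]\le x$ for all $x$.

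So, with the stated probability, the ratio in step 1, $\varphi'/\varphi$, and $\zeta$ are at least $2^{-Q}$ in every turn. If player $i$ fixes $t_i$ coordinates in all its executions of step 3, then
$$1\ge\nu(\mathcal A_i)\,2^{-3(p+1)Q}(1+\varepsilon)^{t_i/b}.$$
Thus $t_i=O(pbQ/\varepsilon)=|Z|\Gamma^{-6+o(1)}$. Step 1 touches no new sites, and there are $\Gamma^{o(1)}$ players. ∎

**Expanding along paths.** Set $f_i=\mu_{\mathcal H}(\mathcal A_i')/\nu(\mathcal A_i')$ and $F_i=f_i\chi_i$. Let $\Delta$ be the difference in $\mathbb E_g\prod_iF_i$ between hybrids $j$ and $j-1$, where $g$ denotes the gauges of the active inner vertices. Summing over the pieces of each $\mathcal A_i$ shows that the contribution of $\rho$ to (4) is at most
$$\mathbb E_{\tau',T}|\Delta|.\tag{5}$$

Since $\mu_{\mathcal H}\le|\mathbb G|^b\nu$, we have $|\Delta|\le|\mathbb G|^b$. For the same reason, $\Delta=0$ unless $\nu(\mathcal A_i)\ge2^{-2Q}|\mathbb G|^{-b}\ge2^{-3Q}$ for all $i$.

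An *item law* is any distribution on item values of the following form. Give the active inner vertices independent uniform gauges, and give the active leaves the gauges recorded in $\rho$. Generate cosets and labels as in hybrid $j-1$. Then re-randomize bit $r$ of the labels on some set of edges that does not depend on $T$ or $\tau'$.

For an item law, let $\Lambda$ be the probability that all fixed items take their fixed values, divided by the same probability for independent uniform values.

**Lemma 4.11.** *Let $\gamma$ range over the root-to-leaf paths of $\mathcal T$ whose edges are all items. There is an item law for each $\gamma$, with ratio $\Lambda_\gamma$, such that*
$$|\Delta|\le4\sum_\gamma\Lambda_\gamma\,\Gamma^{-2\,\mathrm{free}(\gamma)},$$
*where $\mathrm{free}(\gamma)$ is the number of edges of $\gamma$ that are not fixed.*

*Proof.* If $e_0$ is not an item, then $\Delta=0$. Otherwise, let $\phi_x\in\{\pm1\}$ encode bit $r$ of the gauge of $x$, and condition on all other bits. By Lemma 4.1(3), the site player's factor does not depend on the $\phi_x$. The factor of an item $e=xy$ can be written as
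$$F_e=F_e^0+F_e^1\phi_x\phi_y,\qquad|F_e^1|\le F_e^0.$$
Here $F_e^0$ is the average of $F_e$ over bit $r$ of the nominal label.

Suppose $e$ is not fixed. Lightness gives $1-\varepsilon|\mathbb G|\le f_e\le1+\varepsilon$. Also $\mu_{\mathcal H}(\mathcal A_e)/\nu(\mathcal A_e)\in[\eta,|\mathbb G|]$ for every nominal label, so $\chi_e$ varies by at most $\log(|\mathbb G|/\eta)/Q\le\varepsilon$. Consequently,
$$F_e,F_e^0\le1+\varepsilon,\qquad|F_e^1|\le\varepsilon|\mathbb G|=\Gamma^{-2}.\tag{6}$$

The two hybrids differ in the sign of $F_{e_0}^1$. Writing $e_0=x_0y_0$, we get
$$\Delta=\pm2\,\mathbb E_g\Big[F_{e_0}^1\phi_{x_0}\phi_{y_0}\prod_{i\ne e_0}F_i\Big].$$
Let $e_i=x_0y_i$, for $1\le i\le t$, be the other edge items at $x_0$. Substitute the identity
$$\prod_{i=1}^tF_{e_i}=\prod_{i=1}^tF_{e_i}^0+\sum_{i=1}^t\Big(\prod_{1\le i'<i}F_{e_{i'}}^0\Big)F_{e_i}^1\phi_{x_0}\phi_{y_i}\Big(\prod_{i'>i}F_{e_{i'}}\Big).$$
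The first term vanishes when we average over $\phi_{x_0}$. In each other term, the explicit factor $\phi_{x_0}$ is replaced by $\phi_{y_i}$. Repeat at $y_i$, using the items joining it to its children, and continue down to the leaves.

We obtain at most one term for each path $\gamma$. It contains $F_e^1$ for $e\in\gamma\cup\{e_0\}$, contains $F_e^0$ for some other edges determined by $\gamma$, and contains $F_e$ for the rest.

Take absolute values. Use (6) for unfixed edges, and use $|F_e^1|\le F_e^0$ and $\chi_e\le1$ for fixed edges. For a fixed edge, $f_e$ is $|\mathbb G|$ times the probability that its label takes the fixed value. By lightness, the site player's factor is at most $1+\varepsilon$ times the corresponding likelihood ratio for its fixed items. Players without items have factors at most 1.

The term is therefore at most $(1+\varepsilon)^{b+1}\Lambda_\gamma\Gamma^{-2\,\mathrm{free}(\gamma)}$, where the item law re-randomizes the edges that appear as $F_e^0$ or $F_e^1$. Finally, $(1+\varepsilon)^{b+1}\le2$. ∎

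### 4.4 Long Paths Cannot Be Followed

The next lemma is where the number of passes matters.

**Lemma 4.12.** *For every path $\gamma$ in Lemma 4.11 and every item law,*
$$\mathbb E_{\tau',T}\left[\Lambda\,\Gamma^{-2\,\mathrm{free}(\gamma)}\,\mathbf 1[\text{at most }|Z|\Gamma^{-5}\text{ sites are touched}]\right]\le\Gamma^{1-m}.$$

*Proof.* Modify the branching walk so that its first $\ell/2$ steps along $\gamma$ choose uniformly from the entire opposite side of the cell. By Lemma 4.9, drawing $T$ from this walk costs a factor of at most $2(2/\eta)^{\ell/2}\le\Gamma$. An item that now lands on a non-blank coordinate is simply never fixed. We prove the bound $\Gamma^{-m}$ for this walk.

For $K\subseteq V(\mathcal T)$, define $\Lambda^K$ like $\Lambda$, using only fixed items whose vertices all lie in $K$. It depends only on the transcript and $T|_K$.

We use the following *removal rule*. Suppose an item is the only fixed item among an active inner vertex $x$ and its incident edges. The uniform gauge of $x$ makes this item uniform and independent of the other fixed items. Removing it therefore does not change the ratio.

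*Step 1: one message.* For fixed $K$ and $T$, a message multiplies $\Lambda^K$ by at most $1+2\Gamma^{-2}$ in conditional expectation.

To prove this, write $\Lambda^K$ as an average over item values $\xi$ drawn from the item law. Each fixed item contributes its alphabet size times the indicator that its value agrees with $\xi$.

The site player first fixes a set of coordinates determined by the earlier transcript. By lightness, the new factors have a product of mean at most $1+\varepsilon$. Any further items that it fixes have no fixed incident edges, so the removal rule applies to them.

An edge player has at most one item. Suppose this item lies in $K$, is blank, and is not yet fixed. Let $\lambda$ be its label and $\xi_e$ its value in $\xi$. Lightness before and after the message gives
$$1+\varepsilon\ge|\mathbb G|\Pr[\lambda=\xi_e]\ge(1-\varepsilon|\mathbb G|)\Pr[\text{stays unfixed}]+|\mathbb G|\Pr[\text{becomes fixed},\ \lambda=\xi_e].$$
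So the new factor has mean at most $1+\varepsilon+\varepsilon|\mathbb G|\le1+2\Gamma^{-2}$.

*Step 2: regions and cores.* Write $\gamma=x_0,\dots,x_\ell$. A vertex of $\mathcal T$ has *foot* $i$ if its nearest vertex on $\gamma$ is $x_i$. Its *depth* is its distance to $x_i$.

Take the $m$ *centers* $c=(2i-1)(2p+2)m$, for $i\in[m]$. In phase $t$, let $r_t=(2p+3-t)m$. The *region* of $c$ consists of the vertices whose foot $i$ satisfies $|i-c|<r_t$. Its *core* consists of the vertices of the region with $|i-c|\le r_t-m$ or with depth at least $m$.

The regions are disjoint, and all their feet are less than $\ell/2$. The region in phase $t+1$ lies inside the core in phase $t$.

A center *dies* at the first message after which a vertex of its current core has a touched image. Let $K_v$ be the complement of the regions of the centers that are alive when message $v$ begins, using the radius of that message's phase. Let $K_{N+1}=V(\mathcal T)$. These sets increase with $v$.

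We claim that immediately after message $v$,
$$\Lambda^{K_{v+1}}=\Lambda^{K_v}.\tag{7}$$
Consider a region outside $K_v$. None of its vertices was touched at the start of the current phase. In a site phase, its fixed items are therefore vertices with no fixed incident edges, and the removal rule applies.

In an edge phase, the fixed items meeting the region are edges. Call its leaves and its two bounding vertices $x_{c\pm r_t}$ *anchors*. Any path between two anchors has an internal vertex in the core, and so has two edges meeting the core. But at most one fixed edge meets the core: there was none before this message, and the speaker holds at most one item.

Each component of these fixed edges thus has at most one anchor. We can remove all of them by repeatedly applying the removal rule at a non-anchor vertex of degree one. The same holds for any subset of them, which proves (7).

*Step 3: cores are hard to find.* Let $K$ be the complement of some of the regions of one phase. Given $T|_K$, the images of those regions are independent. We claim that any core vertex lands on any given site with conditional probability at most
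$$(2/\eta)^mh^2/|Z|.\tag{8}$$

A uniform step of type $e$ resamples the coordinates in $J_e$. Every step of the walk is pointwise at most $2/\eta$ times a uniform step. For a vertex of depth at least $m$, apply Lemma 4.2 to its last $m$ steps to get (8).

For any other core vertex, its foot has at least $m$ uniform steps on each side before reaching $K$. All but at most $2d$ coordinates are resampled on both sides. These coordinates of the foot's position are independent and uniform given $T|_K$. So each position has probability at most $h^2/|Z|$. Each of the fewer than $m$ remaining steps multiplies the largest probability by at most $2/\eta$. This proves (8).

Consequently, a given set of at most $|Z|\Gamma^{-5}$ sites meets the image of a given core with conditional probability at most $b(2/\eta)^mh^2\Gamma^{-5}\le\Gamma^{-2}$.

*Step 4: summing over death times.* Fix a *schedule*, which specifies for each center the message at which it dies, or that it survives. There are $(N+1)^m$ schedules, and each determines the sets $K_v$. Let $\mathcal E_v$ be the event that, after message $v$:

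- equality (7) holds for these sets;
- at most $|Z|\Gamma^{-5}$ sites are touched;
- each center scheduled to die at $v$ has a touched core vertex.

Let $L_v$ be the value of $\Lambda^{K_{v+1}}$ after message $v$, multiplied by the indicator of $\mathcal E_1\cap\dots\cap\mathcal E_v$. Then $L_0=1$, and $L_v$ depends only on the first $v$ messages and $T|_{K_{v+1}}$.

Suppose $t_v$ centers are scheduled to die at $v$. On $\mathcal E_v$ we may replace $\Lambda^{K_{v+1}}$ by $\Lambda^{K_v}$. Since $T$ and $\tau'$ are independent, we can average over $T$ given $T|_{K_v}$, using Step 3. We then average over message $v$, using Step 1. This gives
$$\mathbb EL_v\le\Gamma^{-2t_v}(1+2\Gamma^{-2})\,\mathbb EL_{v-1}.$$
So $\mathbb EL_N\le2\Gamma^{-2t}$ for a schedule with $t$ deaths.

If this is the actual schedule and at most $|Z|\Gamma^{-5}$ sites are touched, then $L_N=\Lambda$. Each surviving center $c$ gives an unfixed edge $x_cx_{c+1}$, so $\mathrm{free}(\gamma)\ge m-t$. Summing over schedules bounds the expectation by
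$$2(N+1)^m\Gamma^{-2m}\le\Gamma^{-m}.\qquad∎$$

*Proof of Lemma 4.8.* Combining (5) with Lemmas 4.9–4.12, the left side of (4) is at most
$$2e^{-\Gamma^{1/3}}+3N2^{-Q}|\mathbb G|^b+4b\Gamma^{1-m}.$$
This is at most $|Z|^{-2}$, because $Q\ge\Gamma$, $m=\theta^2$, and $|Z|\le\Gamma^{O(\theta)}$. We showed above that (4) implies the lemma. ∎

### 4.5 From Protocols to Streaming Algorithms

**Lemma 4.13.** *Suppose a deterministic algorithm with $|Z|\Gamma^8$ bits of memory makes $p$ passes over a stream of $\Gamma^{3+o(1)}$ segments. Suppose the segments of a table occur consecutively, and the rest of the stream is independent of that table. Let $\Pi$ list the memory states at the ends of all segments. For a uniformly random key $\kappa$,*
$$\mathbb E_{\kappa,\Pi}\,\mathrm{TV}\big(\mathrm{tag}(\kappa)\mid\Pi,\ \mathrm{tag}(\kappa)\big)\le\Gamma^{-2}.$$

*Proof.* Fix a stage $t<H$, and let $(\omega,\beta,e_0,r)$ be quadruple number $t+1$. Let $D_\kappa$ be the data of block $\beta$ of $G_{\kappa,\omega}$. Let $\mathcal W$ consist of all tags, together with the plans and injections of these blocks for all keys.

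The variables $D_\kappa$ are independent given $\mathcal W$, so
$$\sum_\kappa I(D_\kappa;\Pi\mid\mathcal W)\le|\Pi|\le|Z|\Gamma^{11+o(1)}.$$
The event that $\kappa$ has stage $t$ is determined by $\mathcal W$ and has probability $1/(2H)$. Conditioned on it, the information averages at most $|Z|\Gamma^{-16+o(1)}$ over the $\Gamma^{30}$ keys.

Fix $\kappa$ and all of $\mathcal W$ except the stage of $\kappa$ and the plan of its block. If $\omega$ lies in its target, stages $t$ and $t+1$ give the same stream distribution. Otherwise they differ in one voltage bit of this block.

The algorithm then gives a protocol for the game of Section 4.3, with input $D_\kappa$ and transcript $\Pi$. Edge player $e$ privately samples the type-$e$ labels of the other keys from their plans, and runs the algorithm on segment $(\omega,\beta,e)$. The site player privately samples the other keys' cosets. By Observation 4.4, it can then generate the rest of the stream and run the algorithm on it. These private samples are independent across players because the other keys' plans are fixed.

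By Lemma 4.8, the laws of $\Pi$ at stages $t$ and $t+1$ are at distance at most $\Gamma^{-6+o(1)}$, on average over $\kappa$ and its target. Summing over stages, the law at any stage is at average distance at most $\Gamma^{-3+o(1)}$ from the law at stage 0. The latter does not depend on the target. So the joint law of $\Pi$ and the tag is, on average, within twice this distance of the product of its marginals. ∎

We can now prove the two theorems.

**Theorem 4.14.** *Let $n$ be sufficiently large, let $\theta=\lceil\log\log n\rceil$, and let $\alpha\ge2$ and $p\ge1$ satisfy $p^4\log\alpha\le(\log n)/\theta^{20}$. Any randomized $p$-pass algorithm that distinguishes $\mathrm{OPT}=1$ from $\mathrm{OPT}>\alpha$ on $n$-vertex graphs, with probability at least $2/3$, uses more than $n^{1+1/(1000\theta)}$ bits of memory.*

*Proof.* Suppose otherwise. Since $k\ge(\log n)/\theta$, the memory is at most $|Z|\Gamma^8$. Run the algorithm on the hard instance. By Lemma 4.7, we can fix its coins so that, conditioned on validity, it determines $Y_{p+1}$ with probability at least $0.6$.

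The key $\kappa_1$ and the $p$ tables are independent. Conditioning on a prefix of $\Pi$ imposes separate constraints on each of them, so they remain independent. The conditional law of a table changes only while its own segments are read.

Let $\Pi_j$ be the prefix that ends with table $j$ in pass $j$. Let $\delta_j(\kappa)$ be the distance between the conditional law, given $\Pi_j$, and the prior law of the tag of $\kappa$ in table $j$. By Lemma 4.13, $\delta_j(\kappa)$ has mean at most $\Gamma^{-2}$ for an independent uniform key $\kappa$.

The key $\kappa_1$ is uniform given $\Pi_1$, because the final segment has not been read. For $j>1$, table $j-1$ is not read between $\Pi_{j-1}$ and $\Pi_j$. So the expected distance from uniform of $\kappa_j$ given $\Pi_j$ is at most $\mathbb E\,\delta_{j-1}(\kappa_{j-1})$. Since $0\le\delta_j\le1$,
$$\mathbb E\,\delta_j(\kappa_j)\le\Gamma^{-2}+\mathbb E\,\delta_{j-1}(\kappa_{j-1}).$$
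By induction, $\mathbb E\,\delta_p(\kappa_p)\le p\Gamma^{-2}$.

Table $p$ is not read after $\Pi_p$. Hence, given $\Pi$, $\kappa_1$, and the first $p-1$ tables, the tag of $\kappa_p$ is within expected distance $p\Gamma^{-2}$ of its prior. The probability that the instance is valid and the algorithm determines $Y_{p+1}$ is therefore at most
$$\tfrac12\cdot2^{-p}+p\Gamma^{-2}<0.6\cdot2^{-p}.$$
This is a contradiction. ∎

The maximum load of an $\alpha$-approximate assignment distinguishes the two cases, so Theorem 1.1 follows. It applies in particular to all-norm load balancing, which includes the $\ell_\infty$-norm.

**Theorem 4.15.** *Under the same assumptions, any randomized $p$-pass algorithm that estimates the maximum matching size of an $n$-vertex bipartite graph within a factor $\alpha$, with probability at least $2/3$, uses at least $n\Gamma^{-30}=n^{1-o(1)}$ bits of memory.* (An estimate of $\mu$ must lie in $[\mu/\alpha,\mu]$.)

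*Proof.* By Lemma 4.5 and the inequality $1-5\eta>3\eta\alpha$, such an algorithm distinguishes open from closed gadgets. Fix its coins so that it is correct with probability at least $0.6$ on their equal mixture.

Take a table whose targets are uniform in $\{\emptyset,\Omega\}$. Fix $\omega$, and run one copy of the algorithm on each $G_{\kappa,\omega}$. If a copy uses fewer than $n\Gamma^{-30}$ bits, the total memory is less than $n\le|Z|\Gamma^8$.

For every key, with probability at least $0.3$ its stage is $H$ and the output identifies its target. This probability would be $0.25$ if the tag were independent of $\Pi$, contradicting Lemma 4.13. Finally, $\Gamma\le n^{1/(600\log W)}=n^{o(1)}$. ∎
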